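\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\calq}{\mathcal{Q}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\GG}{\mathrm{GG}}
\newcommand{\ord}{\mathrm{ord}}

\title{A geometric description of the base locus of jet differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $X$ be a complex projective variety with an ample line bundle $L$, and let $J_k\to X$ be the space of $k$-jets of parametrized curves in $X$. A jet differential of order $k$ and \emph{twist} $d$ is a section over $J_k$ of the pullback of $L^d$, and we call it \emph{negative} if $d<0$. On a smooth variety, a negative jet differential is a differential equation satisfied by every entire curve. The approach to hyperbolicity developed by Green and Griffiths \cite{gg} and Demailly \cite{dem} therefore has two steps: to construct negative jet differentials, and to determine their common zeros. The first step motivated the study of reparametrization invariants by B\'erczi and Kirwan \cite{bk}, and it was carried out for all varieties of general type in \cite{dem11}. This paper is about the second.

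Let $B(X)$ be the set of formal arcs in $X$ at which all negative jet differentials, of all orders, vanish. The \emph{Green--Griffiths locus} $\GG(X)$ is the Zariski closure of the set of origins of the non-constant arcs in $B(X)$. For general hypersurfaces of high degree, the base locus on regular jets has been bounded by constructing sections on the universal family \cite{dmr,brotbek,bk24}. Lang \cite{lang} asked whether the Green--Griffiths locus is always the Zariski closure of the union of the entire curves. It is not. A product of two curves has $\GG(X)=X$, as Green observed, and Diverio and Rousseau \cite{dr} showed that the same holds for any variety with a foliation by curves whose canonical bundle is not big, for instance a Hilbert modular surface. Guo, Hou and Xie \cite{ghx} have recently proved the Green--Griffiths--Lang conjecture for surfaces, extending McQuillan's theorem \cite{mcq98}. Their proof studies the dynamics of the foliation obtained from one differential equation, and does not aim to determine the base locus.

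The natural way to study a base locus is by induction. One restricts to the zeros of the sections already found and looks for new sections there, as in \cite{bog,dem15}. However, the new sections have no evident reason to come from $X$. The tautological bundle on the projectivized jet space is not nef unless $\Omega_X$ is, so Nakamaye's theorem \cite{nak} does not apply. Even the derivative of a negative jet differential $P$ is well defined only where $P$ vanishes. We will show that in the absence of rational curves this difficulty disappears once the order is allowed to grow.

\begin{theorem}\label{ext}
Let $X$ be a projective variety, possibly singular, which contains no rational curve. Let $S\subset J_{k_0}$ be the reduced common zero set of finitely many homogeneous negative jet differentials, and let $Q$ be a homogeneous section of $L^{-q}$ over $S$, where $q>0$. Then for all large $k$ there are negative jet differentials of order $k$ on $X$ whose common zeros are exactly the $k$-jets lying over $S\cap\{Q=0\}$.
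\end{theorem}

This leads to an exact description of the Green--Griffiths locus in every dimension. We write $X_k=(J_k\setminus X)/\CC^*$ for the weighted projective bundle of non-constant jets, $H$ for the class of $\calo_{X_k}(1)$, and $\widetilde Y$ for a desingularization of a variety $Y$.

\begin{theorem}\label{main}
Let $X$ be a projective variety which contains no rational curve.
\begin{enumerate}
\item[(i)] There are finitely many negative jet differentials $P_1,\dots,P_r$ such that $B(X)$ is the set of formal solutions of the differential equations $P_1=\dots=P_r=0$.
\item[(ii)] $\GG(X)$ is the union of the positive-dimensional subvarieties $Y\subseteq X$ with $\GG(\widetilde Y)=\widetilde Y$. In particular it has no isolated points, and its one-dimensional components have geometric genus one.
\item[(iii)] A closed subset $T\subseteq X$ contains $\GG(X)$ if and only if there exist $k$ and $\varepsilon>0$ such that
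\[H\cdot\Gamma\ \ge\ \varepsilon\, L\cdot\Gamma\]
for every irreducible curve $\Gamma\subset X_k$ containing a regular jet with origin outside $T$.
\end{enumerate}
\end{theorem}

Thus the Green--Griffiths locus, like Lang's special set, depends only on the birational types of the subvarieties of $X$ and not on how they are embedded. One consequence needs no hypothesis on $X$. It has the form of the Nakai--Moishezon criterion, and it says exactly when hyperbolicity can be proved by global jet differentials alone.

\begin{corollary}\label{nakai}
A projective variety $X$ has $\GG(X)=\emptyset$ if and only if $\GG(\widetilde Y)\ne\widetilde Y$ for every subvariety $Y\subseteq X$ of positive dimension.
\end{corollary}

For surfaces we obtain a converse to the examples of Green and of Diverio and Rousseau. By a Hilbert modular surface we mean a projective model of the quotient of the bidisc by an irreducible lattice, which may be cocompact.

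\begin{theorem}\label{surf}
Let $X$ be a smooth projective surface of general type.
\begin{enumerate}
\item[(i)] If $X$ contains no rational curve, then either $\GG(X)=X$, or $X$ has finitely many curves of geometric genus one and $\GG(X)$ is their union.
\item[(ii)] Suppose that $\Omega_X$ is big, as it is when $c_1^2>c_2$, and that $X$ is birational to a possibly singular projective surface with no rational curve. Then $\GG(X)=X$ if and only if $X$ is rationally dominated by a product of two curves or by a Hilbert modular surface.
\end{enumerate}
\end{theorem}

So for a hyperbolic surface with $c_1^2>c_2$, the two known examples account for every negative answer to Lang's question. We do not know whether the hypothesis on rational curves can be dropped, or whether (ii) holds when $\Omega_X$ is not big. Our results concern all jet differentials, and we make no claim about the smaller algebra of reparametrization invariants or its finite generation.

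The paper is arranged as follows. In $\S$2 we fix notation and recall two ways of finding points of $\GG(X)$. In $\S$3 we test jets against polynomial curves, and use the resulting Pl\"ucker coordinates to show that $H$ fails to be nef by at most $O(1/k)$. In $\S$4 this estimate and a blow-up give Theorem \ref{ext}. In $\S$5 we combine Theorem \ref{ext} with a non-archimedean Schwarz lemma to prove Theorem \ref{main}, and $\S$6 treats surfaces.

\section{Arcs and jet differentials}

Varieties are reduced, irreducible and of positive dimension. The scheme $J_k=J_k(X)$ parametrizes morphisms $\mathrm{Spec}\,\CC[t]/(t^{k+1})\to X$, and we identify $X$ with the constant jets. A jet $\gamma$ is \emph{regular} if $\gamma'(0)\ne0$. The action $\gamma(t)\mapsto\gamma(\lambda t)$ of $\CC^*$ grades the functions on $J_k$ by \emph{weight}, so that
\[J_k=\mathrm{Spec}_X\bigoplus_{m\ge0}\cale_{k,m},\qquad X_k=\mathrm{Proj}_X\bigoplus_{m\ge0}\cale_{k,m},\qquad \cale_{k,0}=\calo_X .\]
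The sheaves $\cale_{k,m}$ are coherent, and they are locally free if $X$ is smooth. We use the same letter for $L$ and its pullbacks. The class $H$ is $\QQ$-Cartier, and $H+bL$ is ample for $b\gg0$.

A homogeneous jet differential of weight $m$ and twist $d$ is a section of $\cale_{k,m}\otimes L^d$. A nonzero negative one has $m>0$. If a homogeneous jet differential does not vanish identically over an irreducible curve $\Gamma\subset X_k$, then
\begin{equation}\label{degree}
(mH+dL)\cdot\Gamma\ge0 .
\end{equation}
For this it need only be defined on the cone over $\Gamma$.

Let $\pi:J=\varprojlim J_k\to X$ be the scheme of arcs. Its structure sheaf has a derivation $\partial$, the total derivative. Over an affine open subset of $X$, its coordinate ring is finitely generated as a differential algebra. We give $B(X)\subset J$ the reduced structure. It does not depend on $L$, since we may raise a jet differential to a power and multiply it by sections of a globally generated line bundle. We will therefore take $L$ to be very ample.

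Note that $\GG(X)$ is defined by arcs. If one used non-constant $k$-jets for each $k$ separately, one would also count jets such as $x+t^kv$, which need not be truncations of arcs in $B(X)$.

\begin{lemma}\label{push}
Let $Z$ be a smooth projective variety with $\GG(Z)=Z$, and let $\phi:Z\dashrightarrow X$ be generically finite onto its image. Then the image lies in $\GG(X)$.
\end{lemma}

\begin{proof}
The map $\phi$ is defined in codimension one and $\phi^*L$ is big. Let $A$ be ample on $Z$, and choose $b>0$ and a nonzero section $\sigma$ of $\phi^*L^b\otimes A^{-1}$. If $P$ has twist $-p<0$, then $\sigma^p(\phi^*P)^b$ extends to a jet differential on $Z$ with values in $A^{-p}$. Hence, on the dense open set where $\phi$ is defined and unramified and $\sigma\ne0$, the map $\phi$ takes non-constant arcs of $B(Z)$ to non-constant arcs of $B(X)$.
\end{proof}

In particular the condition $\GG(Z)=Z$ is a birational invariant of smooth projective varieties.

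\begin{lemma}[\cite{dr}]\label{fol}
If a smooth projective variety $Z$ has a possibly singular foliation by curves $\calf$ such that $K_\calf$ is not big, then $\GG(Z)=Z$.
\end{lemma}

\begin{proof}
Let $P$ be a jet differential with values in $A^{-1}$, where $A$ is ample. Restrict it to the arcs lying in leaves. In a flow box with leaf coordinate $u$, it becomes a polynomial in $u',\dots,u^{(k)}$. A change of flow box multiplies each $u^{(j)}$ by the same transition function and adds terms of degree at least two. So if the restriction is nonzero, the coefficients of its monomials of least degree $s$ are sections of $K_\calf^s\otimes A^{-1}$. These extend across the singular set, which has codimension at least two. This is impossible, so all these arcs lie in $B(Z)$.
\end{proof}

This applies in particular to curves of genus at most one.

\section{Polynomial test curves}

Let $L$ embed $X$ in $\PP^N$ as the zero set of forms of degree at most $a$, where $a\ge2$. The hypothesis on rational curves is used only through the following statement.

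\begin{prop}\label{nef}
If $X$ contains no rational curve, then $H+\frac{2a^2}{k}L$ is nef on $X_k$.
\end{prop}

As in the test curve model of \cite{bsz,bk}, we attach a linear system to each jet and take its minors. Here the system expresses that a polynomial curve has the given jet. Its minors are the classical determinants of simultaneous Pad\'e approximation.

\begin{proof}
Put $R=\CC[t]/(t^{k+1})$. A jet $\gamma$ is represented by a vector $x(t)\in R^{N+1}$ with $x(0)\ne0$, which is unique up to a unit of $R$. The spaces
\[\calq_\gamma=R^{N+1}/R\,x(t)\]
form a vector bundle $\calq$ of rank $N(k+1)$ on $J_k$. Each quotient $t^j\calq/t^{j+1}\calq$, for $0\le j\le k$, is the pullback of $T_{\PP^N}(-1)$. Hence $\det\calq=L^{k+1}$.

Let $e_0,\dots,e_N$ be the standard basis of $\CC^{N+1}$. For a set $\Sigma$ of $N(k+1)$ monomials $t^je_i$, the wedge product of their images in $\calq$ is a jet differential $\Delta_\Sigma$ of twist $k+1$. The substitution $t\mapsto\lambda t$ multiplies $t^je_i$ by $\lambda^j$ and acts on $\det\calq$ by $\lambda^{Nk(k+1)/2}$. So $\Delta_\Sigma$ is homogeneous of weight
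\[w(\Sigma)=\frac{Nk(k+1)}2-\sum_{t^je_i\in\Sigma}j .\]

Let $r_j$ be the dimension of the span in $\calq_\gamma$ of the monomials of degree at most $j$. These monomials span $\calq_\gamma/t^{j+1}\calq_\gamma$, so $r_j\ge N(j+1)$. Choose $\Sigma$ to be a basis of $\calq_\gamma$ with $r_j$ elements of degree at most $j$ for each $j$. Then $\Delta_\Sigma(\gamma)\ne0$ and
\begin{equation}\label{weight}
w(\Sigma)=\sum_{j=0}^k\bigl(r_j-N(j+1)\bigr).
\end{equation}

Now let $\Gamma\subset X_k$ be an irreducible curve, and let $\gamma$ represent a general point of it. Let $\ell$ be the largest integer such that $\gamma$ is constant modulo $t^\ell$, and put $e=\lfloor k/a\rfloor$.

\medskip
\noindent\textbf{Case 1:} $\ell\le k-e$. We claim that the monomials of degree at most $e$ are independent in $\calq_\gamma$. If not, there is a nonzero vector $y(t)$ of polynomials of degree at most $e$ with $y\equiv ux \pmod{t^{k+1}}$ for some $u\in R$. For each defining form $F$ of $X$, the polynomial $F(y(t))$ has degree at most $ae\le k$ and is divisible by $t^{k+1}$, so it is zero. Thus $y$ defines a morphism $\PP^1\to X$, which must be constant. Hence $y=g(t)y_0$ for a fixed vector $y_0$, and $g$ and $u$ vanish at $0$ to the same order, which is at most $e$. Cancelling, we find that $\gamma$ is constant modulo $t^{k+1-e}$, a contradiction.

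Thus $r_j=(N+1)(j+1)$ for $j\le e$, and \eqref{weight} gives
\[w(\Sigma)\ge\frac{(e+1)^2}2\ge\frac{(k+1)^2}{2a^2}.\]
By \eqref{degree} we have $(H+\frac{2a^2}{k+1}L)\cdot\Gamma\ge0$.

\medskip
\noindent\textbf{Case 2:} $\ell>k-e$, so that $\ell>k/2$. On the closed set of jets which are constant modulo $t^\ell$, the coefficient of $t^\ell$ is a well-defined tangent vector to $\PP^N$, of weight $\ell$. Since $\Omega_{\PP^N}(2)$ is globally generated, one of its sections is nonzero on the vector attached to $\gamma$. By \eqref{degree} we have $(\ell H+2L)\cdot\Gamma\ge0$. This suffices, because $2/\ell<4/k\le 2a^2/k$.
\end{proof}

\section{Extension from the base locus}

In this section we prove Theorem \ref{ext}. The argument is modelled on the theorem of Zariski and Fujita \cite{fujita} that a line bundle which is ample on its base locus is semiample. The point is that all its numerical data are fixed on $J_{k_0}$, whereas the error in Proposition \ref{nef} tends to zero as $k$ grows.

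Let $S$ be cut out by $P_1,\dots,P_r$, where $P_i$ has weight $m_i$ and twist $-p_i\le-1$. Let $Q$ have weight $m$. We may assume that $Q\ne0$. Since $S$ contains the constant jets, we then have $m>0$.

Let $\mathfrak a$ be the ideal sheaf generated by the $P_i$, let $\mathfrak r$ be its radical, and choose $\nu\ge1$ with $\mathfrak r^\nu\subseteq\mathfrak a$. Locally on $X$ the section $Q$ lifts to a jet differential $f$ of weight $m$ and twist $-q$, which is unique modulo $\mathfrak r$. So
\[I=\mathfrak a+\bigl(\mathfrak r+(f)\bigr)^\nu\]
is a globally defined homogeneous ideal sheaf, with zero set $S\cap\{Q=0\}$. Put
\[w=\max(m_1,\dots,m_r,\nu m),\]
fix $k\ge\max(k_0,4a^2w)$, and extend all these ideals to $J_k$. The inclusion $\mathfrak r^\nu\subseteq\mathfrak a$ still holds.

Blow up $I$ on $J_k\setminus X$, and let $\widehat X$ be the quotient of the result by $\CC^*$, which acts with finite stabilizers. Then $\widehat X$ is the blow-up of $X_k$ along the ideal sheaf defined by a sufficiently divisible power of $I$. The exceptional divisor upstairs gives a $\QQ$-Cartier class $E$ on $\widehat X$, and $-E$ is ample over $X_k$.

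\begin{lemma}\label{key}
The class $M=wH-\frac12L-E$ is nef on $\widehat X$.
\end{lemma}

\begin{proof}
Work on the blow-up of $J_k\setminus X$, and let $s$ be the canonical section of the exceptional divisor. Let $\Gamma\subset\widehat X$ be an irreducible curve. If one of the regular sections $P_i/s$ does not vanish identically over $\Gamma$, then
\begin{equation}\label{first}
(m_iH-p_iL-E)\cdot\Gamma\ge0 .
\end{equation}

Suppose instead that they all vanish over $\Gamma$. Consider a local product $g=f^{\nu-j}h_1\cdots h_j$ with $j\ge1$ and $h_1,\dots,h_j\in\mathfrak r$. Then
\[g^\nu=(f^\nu)^{\nu-j}h_1^\nu\cdots h_j^\nu\in I^{\nu-j}\mathfrak a^j ,\]
so $g/s$ vanishes at every point over $\Gamma$. Locally $I$ is generated by these products, the $P_i$ and $f^\nu$. Therefore $f^\nu/s$ vanishes nowhere over $\Gamma$. Its values there do not depend on the lift $f$, because changing the lift alters $f^\nu$ by a sum of such products. Hence the local sections $f^\nu/s$ glue to a nowhere vanishing homogeneous section over $\Gamma$, and
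\begin{equation}\label{second}
(\nu mH-\nu qL-E)\cdot\Gamma=0 .
\end{equation}

In either case $M$ is the sum of the class in \eqref{first} or \eqref{second} and a class $w'H+p'L$ with $0\le w'\le w$ and $p'\ge\frac12$. This last class is nef by Proposition \ref{nef} and the choice of $k$.
\end{proof}

Choose an ample class $A$ on $X_k$, which is a rational combination of $H$ and $L$, such that $A-E$ is ample on $\widehat X$. By Lemma \ref{key}, for small rational $\delta>0$ the class $M+\delta(A-E)$ is ample, and its coefficient of $L$ is negative. So its large divisible multiples are globally generated.

By Serre's theorems for the projective morphisms $\widehat X\to X_k\to X$, the sections of such a multiple are homogeneous jet differentials on $X$ which lie in a power of $I$ on $J_k\setminus X$. They are negative. They have no common zero on $J_k\setminus X$ outside the zero set of $I$, since the blow-up is an isomorphism there. Finally they vanish on the constant jets, which belong to the zero set of $I$. This proves Theorem \ref{ext}. \qed

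\section{Geometric description of the base locus}

Throughout this section $X$ contains no rational curve and $B=B(X)$.

\begin{prop}\label{vanish}
We have $H^0(B,L^{-q})=0$ for all $q>0$.
\end{prop}

\begin{proof}
It suffices to consider a homogeneous section $Q$. Choose homogeneous lifts of $Q$ over a finite affine cover of $X$. Their differences vanish on $B$, so they lie in the radical of the ideal generated by finitely many homogeneous negative jet differentials. All this takes place at some finite order $k_0$. Thus $Q$ comes from a section over a set $S\subset J_{k_0}$ as in Theorem \ref{ext}. By that theorem $Q$ vanishes at every point of $B$, and $B$ is reduced.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $P$ be a negative jet differential, given in local trivializations of $L$ by functions with $P_\alpha=g_{\alpha\beta}P_\beta$. Suppose that $\partial^iP_\alpha$ vanishes on $B$ for all $\alpha$ and all $i<j$. By the Leibniz rule $\partial^jP_\alpha=g_{\alpha\beta}\partial^jP_\beta$ on $B$, so these functions also vanish on $B$ by Proposition \ref{vanish}. By induction every derivative of $P$ vanishes on $B$.

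In characteristic zero the radical of a differential ideal is a differential ideal. Hence the ideal of $B$ is the radical differential ideal generated by the negative jet differentials. The Ritt--Raudenbush theorem \cite{kap} says that the radical differential ideals of a finitely generated differential $\CC$-algebra satisfy the ascending chain condition. So finitely many $P_i$ generate this ideal. Finally, all the derivatives of $P_i$ vanish at an arc exactly when the arc is a formal solution of $P_i=0$.
\end{proof}

It also follows from \cite{kap} that $B$ has finitely many irreducible components $W$, and that the ideal of each is stable under $\partial$. So the arcs of $W$ lie entirely in $Y_W=\overline{\pi(W)}$. We call $W$ \emph{non-constant} if it contains a non-constant arc. In that case $\dim Y_W>0$. Moreover its general arc is regular, since if all first derivatives vanished on $W$ then so would all higher ones. We have
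\begin{equation}\label{union}
\GG(X)=\bigcup_{W\text{ non-constant}}Y_W .
\end{equation}

\subsection{A valuative criterion}

We need to extend Proposition \ref{vanish} to certain rational sections on a single component. By a \emph{valued field} we mean a complete algebraically closed field $K\supset\CC$ with a nontrivial non-archimedean absolute value which is trivial on $\CC$. Let $\calo_K$ be its valuation ring. At an $\calo_K$-point, the fibre of $L$ has a norm which is independent of the local trivialization.

\begin{lemma}\label{val}
Let $W$ be a component of $B$. Let $c$ be a jet differential, of any twist, which is not identically zero on $W$, and let $Q$ be a section of $L^{-q}$ over $W_c=W\setminus\{c=0\}$, where $q>0$. Suppose that $|Q(\gamma)|\le1$ for every valued field $K$ and every $\gamma\in W(\calo_K)$ with $c(\gamma)\ne0$ in $K$. Then $Q=0$.
\end{lemma}

\begin{proof}
A function on the arcs over a standard affine chart of $X$ becomes a global jet differential after multiplication by a power of a homogeneous coordinate. So, replacing $c$ by a multiple and then by a power, we may assume that it vanishes on the other components of $B$ and that $cQ$ is regular on $W$.

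Trivialize $L$ on a chart which meets $\pi(W)$, and let $R$ be the coordinate ring of $W$ over it. We claim that $cQ^n$ is integral over $R$ for every $n\ge1$. If not, there is a valuation $v$ of the fraction field of $R$, non-negative on $R$, with $v(cQ^n)<0$. Then
\[v(Q)<0,\qquad 0\le v(c)<-n\,v(Q).\]
Let $G_1$ be the smallest convex subgroup of the value group containing $v(Q)$, and let $G_0$ be the largest not containing it. Both $c$ and $Q$ are units for the coarsening of $v$ modulo $G_1$. The residue field of this coarsening has a valuation with values in $G_1/G_0$, which embeds in $\RR$. Enlarge this residue field to a valued field $K$. We obtain a homomorphism $R\to\calo_K$ for which $c\ne0$ and $|Q|>1$, contrary to the hypothesis. This proves the claim.

Choose $n$ so that $Q_1=cQ^n$ has negative twist. The ring $R[Q_1]$ is a finite $R$-module contained in $R[1/c]$. As there are finitely many charts, there is an integer $b$ such that $c^bQ_1^j$ is regular on $W$ for all $j\ge0$. Then $c^{b+1}Q_1^j$ extends by zero to the reduced scheme $B$. It has negative twist for large $j$, so it vanishes by Proposition \ref{vanish}.
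\end{proof}

Every nonempty open subset of $W$ contains a nonempty set $W_c$. We will verify the hypothesis of Lemma \ref{val} by the maximum principle on a disc.

Let $\calm$ be the fraction field of $\calo_K[[t]]$. Its elements are meromorphic functions on the open unit disc of $K$. It has two kinds of valuations which we will use. The first are the orders $\ord_{t_0}$ for $|t_0|<1$. The second are the Gauss norms, defined for $0<r<1$ by $|\sum a_jt^j|_r=\max|a_j|r^j$. For all $h\in\calm$ we have
\begin{equation}\label{lld}
|h'|_r\le r^{-1}|h|_r ,
\end{equation}
and if $h$ has no poles in the disc then $|h(0)|\le|h|_r$.

A point $\gamma\in W(\calo_K)$ is a homomorphism $R\to\calo_K$, where $R$ is the coordinate ring of $W$ over a chart $U\subset X$ on which we trivialize $L$. Since $W$ is stable under $\partial$, Taylor expansion gives a differential homomorphism
\[\theta:R\to\calo_K[[t]],\qquad\theta(h)=\sum_{j\ge0}(\partial^jh)(\gamma)\,\frac{t^j}{j!}.\]
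If $c(\gamma)\ne0$, then $\theta$ defines an $\calm$-point of $W_c$, and $\theta(Q)$ takes the value $Q(\gamma)$ at $t=0$. Letting $r$ tend to $1$, we see that the hypothesis of Lemma \ref{val} follows if there is an integer $m$ such that
\begin{equation}\label{schwarz}
\ord_{t_0}\theta(Q)\ge0\ \text{ for }|t_0|<1,\qquad|\theta(Q)|_r\le r^{-m}\ \text{ for }0<r<1 .
\end{equation}
If $W_c$ maps over $X$ to a projective variety $Z$, then by properness each of these valuations has a centre on $Z$, and this centre lies over $U$.

\begin{prop}\label{lift}
Let $W$ be a non-constant component of $B$, and let $Z\to Y_W$ be a desingularization. Then the arcs in a dense open subset of $W$ lift to arcs in $B(Z)$. In particular $\GG(Z)=Z$.
\end{prop}

\begin{proof}
Choose $c$ so that $W_c$ lies over the open set where $Z\to Y_W$ is an isomorphism. Let $Q$ be a jet differential on $Z$ of weight $m$ with values in $L^{-1}$. It defines a section over $W_c$.

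Near the centre of one of our valuations, $Q$ is a polynomial of weight $m$ in the derivatives of regular functions on $Z$, with regular coefficients. The valuation ring of $\ord_{t_0}$ is stable under $d/dt$, which gives the first condition in \eqref{schwarz}. The second follows from \eqref{lld}. By Lemma \ref{val}, $Q$ vanishes on $W_c$.

Now let $P$ be a jet differential on $Z$ with values in $A^{-1}$, where $A$ is ample. Choose $b$ so that $A^b\otimes L^{-1}$ is globally generated, and apply the above to $\sigma P^b$ for each section $\sigma$ of this bundle. It follows that $P$ vanishes on $W_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii) and Corollary \ref{nakai}]
One inclusion is Lemma \ref{push}, and the other follows from \eqref{union} and Proposition \ref{lift}.

A smooth curve $Z$ of genus at least two has $\GG(Z)=\emptyset$. Indeed, sections of $K_Z^b\otimes A^{-1}$ exclude all regular arcs from $B(Z)$, while any non-constant component of $B(Z)$ would contain a regular arc. This gives the statement on one-dimensional components.

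The corollary follows from (ii) when $X$ has no rational curve. If $X$ has one, then both conditions in the corollary fail by Lemmas \ref{fol} and \ref{push}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Suppose that $\GG(X)\subseteq T$. Then the negative jet differentials generate the unit ideal on the quasi-compact scheme of regular arcs over $X\setminus T$. So for some $k$, finitely many homogeneous ones, of weights $m_i$ and twists $-p_i$, have no common zero on the regular $k$-jets over $X\setminus T$. By \eqref{degree} we may take $\varepsilon=\min p_i/m_i$.

Conversely, assume the inequality, and suppose that a non-constant component $W$ has $Y_W\not\subseteq T$. Let $V$ be the closure of its image in $X_k$. A general point of $V$ is a regular jet with origin outside $T$. So the pullback of $H-\varepsilon L$ to $\widetilde V$ has non-negative degree on every covering family of curves, and by \cite{bdpw} it is pseudo-effective. Adding a small ample class, we find a nonzero section over $V$ of $\calo(w)\otimes L^{-q}$ for some $w,q>0$.

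This section defines a nonzero section $Q$ over $W_c$, where $c$ has weight one. Let $\gamma\in W(\calo_K)$ with $c(\gamma)\ne0$. There is a scalar $\lambda\in K$ with $|\lambda|\ge1$ such that the $k$-jet of $\gamma(\lambda t)$ is integral and has non-constant reduction. This jet is an $\calo_K$-point of the punctured cone over $V$, so $|\lambda|^w|Q(\gamma)|\le1$. Lemma \ref{val} gives $Q=0$, a contradiction.
\end{proof}

\section{Surfaces}

Part (i) of Theorem \ref{surf} follows from Theorem \ref{main}(ii), since $\GG(X)$ is closed and contains every curve of geometric genus one.

For part (ii) we recall some facts about foliations on surfaces, for which we refer to \cite{brunella}. By Seidenberg's theorem, any foliation has \emph{reduced} singularities after finitely many blow-ups. At a reduced singularity there are formal coordinates in which a local generator takes the form
\begin{equation}\label{reduced}
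\xi=x\,\alpha(x,y)\frac{\partial}{\partial x}+y\,\beta(x,y)\frac{\partial}{\partial y},\qquad
\alpha(0)\ne0,\quad\frac{\beta(0)}{\alpha(0)}\notin\QQ_{>0},
\end{equation}
where the series $\beta(0,y)$ is nonzero. Further blow-ups preserve reducedness and the Kodaira dimension of $K_\calf$. We will use the following case of the classification of foliated surfaces.

\begin{theorem}[McQuillan, Mendes, Brunella \cite{mcq08,mendes,bru03}]\label{class}
Let $\calf$ be a foliation with reduced singularities on a smooth projective surface of general type. Then $K_\calf$ fails to be big if and only if $\calf$ is birational to an isotrivial fibration or to one of the two tautological foliations of a Hilbert modular surface.
\end{theorem}

The other foliations in the classification are rational and elliptic fibrations, Riccati and turbulent foliations, and quotients of foliations generated by a global vector field. None of these exists on a surface of general type.

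\begin{proof}[Proof of Theorem \ref{surf}(ii)]
If $X$ is dominated by a product of curves or by a Hilbert modular surface, then $\GG(X)=X$ by Theorem \ref{class} and Lemmas \ref{fol} and \ref{push}.

Conversely, suppose that $\GG(X)=X$. Let $X_0$ be a projective surface birational to $X$ with no rational curve, and let $L$ be very ample on $X_0$. By Lemma \ref{push} and \eqref{union}, some non-constant component $W$ of $B(X_0)$ dominates $X_0$.

Since $\Omega_X$ is big, a desingularization $X'$ of $X_0$ has a nonzero negative jet differential of order one. By Proposition \ref{lift} it vanishes on the lifts of the arcs of $W$. The tangent directions of these arcs therefore sweep out an irreducible surface in the bundle of tangent lines to $X'$, which is generically finite over $X'$. At a general point of this surface, the tangent line which the point represents lifts uniquely. This defines a foliation.

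Let $(Z,\calf)$ be a smooth projective model over $X'$ of this foliated surface, with reduced singularities. Then $Z$ is of general type. We have a dominant rational map $W\dashrightarrow Z$ over $X_0$, under which $\partial$ is tangent to $\calf$. An isotrivial fibration is dominated by a product of curves, so by Theorem \ref{class} it remains to prove that $K_\calf$ is not big.

Suppose that $K_\calf$ is big, so that $h^0(Z,K_\calf^m\otimes L^{-1})$ grows quadratically with $m$. In terms of a local generator $\xi$ of $\calf$ and a trivialization of $L$, a section of this bundle is a function $g$. At each singular point we require, in the coordinates \eqref{reduced}, that
\begin{equation}\label{divis}
x^m\ \text{ divides }\ g(x,0),\qquad\bigl(y\,\beta(0,y)\bigr)^m\ \text{ divides }\ g(0,y).
\end{equation}
These are $O(m)$ linear conditions, so for large $m$ a nonzero section satisfies them all. (Compare the treatment of singular points in \cite{mcq98}.)

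Choose $c$ so that $W_c$ maps to the nonsingular locus of $\calf$. On functions from $Z$ we can write $\partial=u\,\xi$ locally on $W_c$, with $u\ne0$. The local expressions $g\,u^m$ define a nonzero section $Q$ of $L^{-1}$ over $W_c$. We will check \eqref{schwarz}, which contradicts Lemma \ref{val}.

Fix one of the valuations in \eqref{schwarz}, choose $\xi$ near its centre on $Z$, and omit $\theta$ from the notation. If the centre is not a singular point of $\calf$, there is a regular function $z$ such that $\xi(z)$ is a unit. Then $u=z'/\xi(z)$, and the required bound follows.

Suppose that the centre is a singular point. Formal series at this point can be evaluated in the completion of $\calm$, to which $d/dt$ extends continuously. There we have
\[x'=u\,x\,\alpha,\qquad y'=u\,y\,\beta ,\]
and $x$ and $y$ are not both zero, by the choice of $c$.

If $y=0$, then by \eqref{divis} $Q$ is the product of $(x')^m$ and a power series in $x$. If $x=0$, it is the product of $(y')^m$ and a power series in $y$. In both cases the bound holds for either kind of valuation.

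Finally let $x$ and $y$ both be nonzero. For a Gauss norm, $u=x'/(x\alpha)$ has norm at most $r^{-1}$ by \eqref{lld}, so that $|Q|_r\le r^{-m}$. For $\ord_{t_0}$ this case cannot occur, because evaluating $\beta/\alpha=(y'/y)/(x'/x)$ at $t_0$ would give
\[\frac{\beta(0)}{\alpha(0)}=\frac{\ord_{t_0}y}{\ord_{t_0}x}\in\QQ_{>0}.\]
This verifies \eqref{schwarz} and completes the proof.
\end{proof}

\end{document}
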